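\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\til}{\widetilde}

\begin{document}

\title{Regluing surface bundles over cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cubulated hyperbolic group has a finite index subgroup that is convex cocompact in the mapping class group of a closed surface. In particular, there are surface bundles with hyperbolic fundamental group over closed hyperbolic manifolds of every dimension. This answers a question of Leininger and Schleimer.
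\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}

Take a compact nonpositively curved cube complex with hyperbolic fundamental group, and form its product with a closed orientable surface $S$ of genus at least two. Cut the product open over the hyperplanes, and glue the pieces back by homeomorphisms of $S$ that are compatible around every square. We call the resulting $S$-bundle a regluing (Section \ref{sec-reglue} describes the ones we use). Our main theorem says that, over a finite cover and for a suitable $S$, some regluing has hyperbolic fundamental group. For manifolds this gives:

\begin{theorem}\label{thm-intro}
For every $n\geq 2$ there are a closed surface $S$ of genus at least two and an $S$-bundle over a closed hyperbolic $n$-manifold whose total space has hyperbolic fundamental group. The base can be taken to be a finite cover of any given closed hyperbolic $3$-manifold, or of any given closed arithmetic hyperbolic manifold of simplest type.
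\end{theorem}

Leininger and Schleimer \cite{LS} asked whether such a bundle exists for some $n\geq 2$. The case $n=2$ goes back to Farb and Mosher \cite{FM}, who also asked for convex cocompact subgroups of $\Mod(S)$ that are not virtually free; see \cite{DDLRS} for a recent account. Reid \cite{Reid} and Kent and Leininger \cite{KL24} asked related questions about hyperbolic $n$-manifold groups in mapping class groups.

Three earlier results come closest. Leininger and Schleimer embedded $\mathbb H^n$ quasi-isometrically in a curve graph, but not equivariantly. Bridson \cite{Bridson} embedded all virtually special groups in mapping class groups, allowing reducible elements. Kent and Leininger \cite{KL24} found purely pseudo-Anosov surface subgroups. Theorem \ref{thm-main-intro} below gives equivariant quasi-isometric embeddings for all cubulated hyperbolic groups, up to finite index.

It is noted in \cite{KL24} as an open problem whether the extension of a purely pseudo-Anosov group of finite type can fail to be hyperbolic. Fibered $3$-manifolds now give closed $4$-manifolds with this property.

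\begin{cor}\label{cor-intro}
There is a closed aspherical surface bundle over a surface whose fundamental group is not hyperbolic, but embeds in a hyperbolic group and so has no Baumslag--Solitar subgroup.
\end{cor}

The converse of the main theorem suggests itself.

\begin{qn}
Is every convex cocompact subgroup of $\Mod(S)$ cubulated?
\end{qn}

\subsection{Regluing}\label{sec-reglue}
Let $\Sigma$ be a closed orientable hyperbolic surface with a base point $*$. Let $\Conf_N$ be the space of ordered configurations of $N$ points, called \emph{particles}, in $\Sigma-\{*\}$. Fix a finite set $\Omega\subset\Conf_N$ of \emph{resting configurations}, containing a base configuration $(b_1,\dots,b_N)$.

A \emph{move} assigns to each $\omega\in\Omega$ a path from $\omega$ to some $\omega'\in\Omega$, and assigns the reverse path to $\omega'$. It is \emph{supported} in $D\subset\Sigma$ if particles outside $D$ stay fixed, while particles in $D$ remain in $D$ and move in a way that depends only on their own positions. Moves with disjoint supports can be performed simultaneously.

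\begin{defn}\label{def-reglue}
Let $G$ act on a CAT(0) cube complex $X$. A \emph{regluing} consists of
\begin{enumerate}
\item a finite cover $S\to\Sigma$ with branch values among $b_1,\dots,b_N$;
\item a move for each hyperplane of $X$, invariant under a finite index subgroup of $G$, such that crossing hyperplanes have moves with disjoint supports.
\end{enumerate}
\end{defn}

The braids that lift to $S$, fixing a chosen point over $*$, form a finite index subgroup of $\pi_1(\Conf_N)$. Let $\Conf^\circ\to\Conf_N$ be the corresponding cover, and call its points over $\Omega$ \emph{states}. Since $X$ is simply connected, a state at one vertex extends by means of the moves to a map $X\to\Conf^\circ$. There are finitely many states, so this map is invariant under a finite index subgroup $Q<G$. We obtain the \emph{monodromy}
$$\rho:Q\to\pi_1(\Conf^\circ)\to\Mod(S).$$
The regluing is \emph{hyperbolic} if an orbit map from $Q$ to the curve graph $\CC(S)$ is a quasi-isometric embedding. Equivalently, $\rho$ has finite kernel and convex cocompact image, or again, the associated extension of $Q$ by $\pi_1(S)$ is hyperbolic \cite{FM,Ham,KL08,MS}. Here is the main theorem (see Theorem \ref{thm-main}).

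\begin{theorem}\label{thm-main-intro}
Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. Then a finite index subgroup of $G$ is isomorphic to a convex cocompact subgroup of $\Mod(S)$ for some closed surface $S$ of genus at least two.
\end{theorem}

A related result is the regluing theorem of Ghosh and Mj \cite{GM}, which builds on \cite{Mosher,BFH,Min}. There the base is a graph, and the gluing maps are \emph{independent}: their laminations share no end, even after translation to other sheets of the finite covers involved. Independence forces all but one of the gluing maps to stretch any given path, and high powers give a hyperbolic group.

In higher dimensions, the gluing maps at crossing hyperplanes have to commute. High powers then generate right-angled Artin groups, whose surface subgroups contain reducible elements \cite{CLM}. We use a similar independence condition, and many small random moves rather than high powers. The proof has three parts.
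\begin{enumerate}
\item Each particle can travel along two independent free subgroups of $\pi_1(\Sigma)$. We build $S$ as a tower of double covers, each branched over some of the lifts of one particle. Independence lets us choose the sheets so that, for every curve, one of the two subgroups moves it (Section \ref{sec-ind}).
\item For a random regluing, the probability that a curve is short at both ends of a long geodesic of $X$ then decays exponentially. The exponent grows with the height of the tower, and can be made to exceed the growth rate of the number of geodesics (Section \ref{sec-main}).
\item A path in $\Mod(S)$ along which curves rarely become short twice makes progress in $\CC(S)$ (Section \ref{sec-stretch}).
\end{enumerate}
Branching over moving points is due to Atiyah and Kodaira \cite{Atiyah,Kodaira}, and it is iterated in \cite{LS}. Pushing points along filling curves goes back to Kra \cite{Kra}. Thurston and Wright proposed using several points for the present problem, as reported and developed in \cite{KL24}. Maps from cube complexes to surface braid groups appear in \cite{CW}.

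\section{Preliminaries on cube complexes and $\Mod(S)$}\label{sec-prel}

Throughout, $G$ is an infinite hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. Geodesics in $X$ are edge paths.

\medskip
\noindent\textbf{Special groups:}
By \cite{Agol,HW}, after passing to a finite index subgroup and subdividing, we may assume the following. The group $G$ is a torsion-free subgroup of a finitely generated right-angled Coxeter group $W$, and $X$ is a $G$-invariant convex subcomplex of the Davis complex of $W$. Quasiconvex subgroups of $G$ are separable. By Minasyan \cite{Minasyan}, every product of finitely many quasiconvex subgroups of $G$ is then closed in the profinite topology.

\begin{lemma}\label{lem-cong}
For every finitely generated right-angled Coxeter group $W$ there is $A$ with the following property. For each integer $r\geq1$, some normal subgroup $W(r)$ contains no nontrivial element of length at most $r$, and has index a power of $2$ that is at most $e^{Ar}$.
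\end{lemma}

\begin{proof}
In the faithful Tits representation, the generators are integer matrices congruent to the identity modulo $2$. Elements of length at most $r$ have entries of size at most $3^r$. Reduce modulo $8^r$.
\end{proof}

\noindent\textbf{Colours:}
Given a finite index subgroup $G_0<G$, a \emph{colour} is a $G_0$-orbit of hyperplanes. Two colours \emph{cross} if they contain hyperplanes that cross.

\begin{lemma}[Types exist]\label{lem-types}
There are $G_0$ and a set $\PP$ of two-element sets of colours, called \emph{types}, such that:
\begin{enumerate}
\item No colour crosses itself, and the two colours of a type do not cross.
\item For any $\pp,\pp'\in\PP$ there are $j\in\pp$ and $k\in\pp'$ that are distinct and do not cross.
\item For every $M$ there is $L$ such that the sequence of colours along any geodesic of length $L$ has $(jk)^M$ as a subsequence, for some $\{j,k\}\in\PP$.
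\end{enumerate}
\end{lemma}

\begin{proof}
We measure the distance between hyperplanes by their carriers, which are convex. By hyperbolicity there is $D$ such that, if two hyperplanes are more than $D$ apart, all geodesics between their carriers meet one ball of radius $D/2$. Thus only finitely many hyperplanes cross both, and any two of those are at most $D$ apart. As $X$ is finite dimensional, a long geodesic crosses many pairwise disjoint hyperplanes. So there is $D'$ such that every geodesic of length $D'$ crosses a \emph{far pair}, meaning two hyperplanes whose distance lies in $(D,D']$. There are finitely many $G$-orbits of far pairs and of crossing pairs.

Let $\HH$ be the set of hyperplanes. Let $\widehat\HH$ be the inverse limit of the finite sets $\HH/G'$ over the finite index normal subgroups $G'$ of $G$. The profinite completion $\widehat G$ acts on it. Hyperplane stabilizers $G_H$ are quasiconvex, so $\HH$ embeds in $\widehat\HH$, and the stabilizer of $H$ in $\widehat G$ is the closure of $G_H$. Call a pair in $\widehat\HH$ crossing, or far, if it is a $\widehat G$-translate of such a pair in $\HH$. These are closed conditions.

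They keep their old meaning on $\HH$. Indeed, suppose an element of $\widehat G$ takes $(H,H')$ to $(aH,a'H')$ with $a,a'\in G$. Then $a^{-1}a'$ lies in the closure of $G_HG_{H'}$, hence in $G_HG_{H'}$. So an element of $G$ does the same.

Next, suppose that $J\in\widehat\HH$ crosses both members of a far pair $H,H'\in\HH$. We claim that $J\in\HH$. Given $G'$, write $J=cJ_1=c'J_2$. Here $J_1,J_2\in\HH$ cross $H,H'$ respectively, and $c,c'$ lie in the closures of $G_H\cap G'$ and $G_{H'}\cap G'$. Choose $g\in G$ with $J_2=gJ_1$. Then $g$ lies in the closure of
$$(G_{H'}\cap G')(G_H\cap G')G_{J_1},$$
and so in this product. Hence $aJ_1=a'J_2$ for some $a\in G_H\cap G'$ and $a'\in G_{H'}\cap G'$. This hyperplane crosses $H$ and $H'$, and agrees with $J$ modulo $G'$. Since $G'$ is arbitrary and only finitely many hyperplanes cross both $H$ and $H'$, the claim follows.

So in $\widehat\HH$ nothing crosses itself, and the members of a far pair are distinct and do not cross. Moreover, there are no two far pairs such that each member of one crosses each member of the other. By compactness the same statements hold in some $\HH/G_0$. Let $\PP$ be the set of images of far pairs. This gives (1), and (2) for disjoint types. If two types share a colour, then (2) follows from (1). Finally, (3) holds with $L=2M|\PP|D'$ by the pigeonhole principle.
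\end{proof}

\noindent\textbf{Braids and covers:}
We take $\pi_1(\Sigma)$ to be the commutator subgroup of the right-angled pentagon group, so that Lemma \ref{lem-cong} applies to it. Put $B_i=\pi_1(\Conf_i,(b_1,\dots,b_i))$. We regard a braid as the isotopy class, relative to $*,b_1,\dots,b_i$, of a homeomorphism of $\Sigma$ that is isotopic to the identity relative to $*$. The kernel of $B_i\to B_{i-1}$ is the point-pushing group
$$\Pi_i=\pi_1(\Sigma-\{*,b_1,\dots,b_{i-1}\},b_i).$$

All covers are connected and carry a base point over $*$. A finite cover of $\Sigma$ is \emph{of level $i$} if its branch values lie among $b_1,\dots,b_i$. A finite index subgroup of $B_i$ lifts to such a cover fixing the base point, and we always use these lifts. A subgroup of $B_i$ \emph{virtually fixes} an object on the cover if some finite index subgroup lifts and fixes it. A \emph{curve} is a nontrivial conjugacy class in the fundamental group; it need not be simple.

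\medskip
\noindent\textbf{Subsurface projections:}
Let $S$ be closed of genus at least two. The graph $\CC(S)$ is hyperbolic \cite{MM1}. Fix a word metric $d$ on $\Mod(S)$ and a complete marking $\mu$. A \emph{domain} is an essential connected subsurface other than a pair of pants; annuli and $S$ itself are included. For a domain $Y$ and $x,y\in\Mod(S)$, let $d_Y(x,y)$ be the diameter of the projection of $x\mu\cup y\mu$ to $\CC(Y)$.

Fix representatives of the finitely many $\Mod(S)$-orbits of simple curves. For a simple curve $c$, let $\|c\|$ be the least length of a mapping class taking a representative to $c$. The number of $c$ with $\|c\|\leq r$ grows at most exponentially in $r$.

\begin{theorem}[Masur--Minsky \cite{MM2}]\label{thm-mm}
There is $K$ such that the following hold for all $x,y\in\Mod(S)$.
\begin{enumerate}
\item We have $d_Y(x,y)\leq Kd(x,y)+K$ for every $Y$. For each $A\geq K$, the sum of those $d_Y(x,y)$ that exceed $A$ agrees with $d(x,y)$ up to multiplicative and additive constants depending on $A$.
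\item If $Y'\subsetneq Y$ and $d_{Y'}(x,y)>K$, then every geodesic in $\CC(Y)$ between the projections of $x\mu$ and $y\mu$ has a vertex that does not cut $Y'$.
\item If $d_Y(x,y)>K$ and $c$ is a boundary curve of $Y$, then $\|x^{-1}c\|\leq Kd(x,y)$.
\end{enumerate}
\end{theorem}

Item (1) is the distance formula, and (2) is the bounded geodesic image theorem. For (3), the large link lemma shows that $Y$ supports a geodesic in a hierarchy from $x\mu$ to $y\mu$. A resolution of the hierarchy is a uniform quasigeodesic of markings, one of which has $\partial Y$ in its base.

\section{Saturation, independence and stretching}\label{sec-sis}

Let $F$ be a free group of rank twice the genus of $\Sigma$, with a fixed basis and Cayley tree $T$. The following is the counterpart of the independence condition of \cite{GM}.

\begin{defn}\label{def-ind}
Two embeddings $\kappa_1,\kappa_2:F\to\pi_1(\Sigma)$ are \emph{independent} if $\kappa_1(F)\cap g\kappa_2(F)g^{-1}=1$ for all $g\in\pi_1(\Sigma)$.
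\end{defn}

We fix independent $\kappa_1,\kappa_2$, each mapping onto $H_1(\Sigma;\Z/2)$. To find them, choose elements with pairwise non-proportional integral homology classes that form two bases modulo $2$, and take large odd powers. Axes of conjugates of two different elements of this list have uniformly bounded overlap. The axis of a nontrivial cyclically reduced word in the powers follows axes of conjugates of its letters, except along pieces of bounded length. This gives both injectivity and independence.

\begin{defn}\label{def-tame}
An \emph{$n$-tame pair} at $(b_1,\dots,b_i)$ is a pair of maps $\alpha_1,\alpha_2$ from the rose $T/F$ to $\Sigma-\{*,b_1,\dots,b_{i-1}\}$, taking the vertex to $b_i$, such that for $e=1,2$:
\begin{enumerate}
\item $\alpha_e$ induces $\kappa_e$ up to conjugacy in $\pi_1(\Sigma)$;
\item a lift $T\to\Hyp$ of $\alpha_e$ sends points at distance at least $n$ to distinct points.
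\end{enumerate}
\end{defn}

We also write $\alpha_e$ for the induced embedding $F\to\Pi_i$. Through $\alpha_e$, the group $F$ acts on the right, by path lifting, on the points over $b_i$ in any cover of level $i-1$ and in its universal cover. Homeomorphisms isotopic to the identity relative to $*$ carry $n$-tame pairs to $n$-tame pairs. The integer $n$ is fixed in this section.

\subsection{Saturated covers and crossing of lines}\label{sec-sat}

In this subsection homology has coefficients in $\Z/2$.

\begin{defn}
A cover $Z\to\Sigma$ of level $i$ is \emph{saturated} if the following holds. Whenever a finite connected graph $\Gamma$ maps to $\Sigma-\{b_1,\dots,b_i\}$ with $H_1(\Gamma)\to H_1(\Sigma)$ onto, its pullback $\Gamma_Z$ is connected and $H_1(\Gamma_Z)\to H_1(Z)$ is onto.
\end{defn}

\begin{defn}\label{def-step}
Let $S'\to Z\to\Sigma$ be covers of level $i-1$. A \emph{$Z$-step} from $S'$ is a cover $S''$ of level $i$ obtained as follows.
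\begin{enumerate}
\item Choose a nontrivial regular unbranched cover $U\to Z$ whose degree is a power of $2$. Let $V$ be the based component of $S'\times_ZU$.
\item Choose $t\in Z$ over $b_i$, and a \emph{transversal over $t$}: a set $P\subset V$ that maps bijectively onto the preimage of $t$ in $U$.
\item Let $S''\to V$ be a double cover branched exactly over $P$. It exists because $|P|$ is even.
\end{enumerate}
\end{defn}

We write $\pi_1(V,P)$ for the orbifold group of $V$ with cone points of order two at $P$. It contains $\pi_1(S'')$ with index two.

\begin{lemma}[Saturation is preserved]\label{lem-sat}
If $Z$ and $S'$ are saturated, then so is $S''$.
\end{lemma}

\begin{proof}
We use the following remark. If a connected graph maps to a surface of finite type and is onto on $H_1$, then its pullback to a regular unbranched cover of $2$-power degree is connected and onto on $H_1$. Indeed, the homology cover of that cover is again regular of $2$-power degree, and a subgroup of a finite $2$-group that maps onto $H_1$ is the whole group.

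Let $\Gamma$ be as in the definition. By the remark, $\Gamma_V$ is connected and maps onto $H_1(V)$. Since $H_1(Z-\{t\})=H_1(Z)$, the remark also shows that $\Gamma_U$ maps onto $H_1(U-\bar P)$, where $\bar P$ is the preimage of $t$.

Given $p\in P$, choose a cycle in $\Gamma_U$ that is homologous in $U-\bar P$ to the meridian of the image $\bar p$ of $p$. Its full preimage in $\Gamma_V$ is homologous in $V-P$ to the sum of the meridians of the points over $\bar p$. Only one of those points lies in $P$, so this sum is the meridian of $p$. Hence $\Gamma_V$ maps onto $H_1(V-P)$. Apply the remark to the double cover of $V-P$.
\end{proof}

Give $S'$ a hyperbolic metric, let $\alpha$ be a member of an $n$-tame pair, and let $\lambda$ be a geodesic line in the universal cover $\til S'$. Every lift $T\to\til S'$ of $\alpha$ is a quasi-isometric embedding, because its composition with the coarsely Lipschitz map $\til S'\to\til\Sigma=\Hyp$ is one. So it embeds $\partial T$ in the circle $\partial\til S'$.

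A \emph{certificate} for $\lambda$ is a pair $(x,u)$, where $x\in\til S'$ lies over $b_i$ and $u$ is a reduced word with $1\leq|u|\leq2n+1$, having the following property. Take any bi-infinite reduced word containing $u$, and lift it through $\alpha$ so that this occurrence of $u$ starts at $x$. Then the two ends of the lift lie in different components of $\partial\til S'-\partial\lambda$. It will be important that the bound on $|u|$ does not depend on $S'$.

\begin{lemma}[Crossing of lines]\label{lem-cross}
If $S'$ is saturated, there is $\Delta=\Delta(S',\alpha)$ such that every point of every geodesic line $\lambda$ is within $\Delta$ of a certificate for $\lambda$.
\end{lemma}

\begin{proof}
A certificate for $\lambda$ is one for all nearby lines, and the unit tangent bundle of $S'$ is compact. So it suffices to find one certificate for each $\lambda$.

The pullback of the rose carries a finitely generated subgroup of $\pi_1(S')$ that maps onto $H_1(S')$. This subgroup is not conjugate into the complement of a simple curve, so every simple curve is crossed by one of its elements. Hence finitely many of its elements fill $S'$, and $\lambda$ crosses a lift of one of their geodesics. Thus some lift $\iota:T\to\til S'$ has ends on both sides of $\lambda$.

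A \emph{half-tree} is a component of the complement of an open edge of $T$. Its \emph{root} is its vertex on that edge. Call a half-tree \emph{left} or \emph{right} if $\iota$ sends all of its ends strictly to that side of $\lambda$. Both kinds exist.

Given a vertex $v$, choose half-trees $A_1,A_2,A_3$ at distance $n$ from $v$, in three different directions. Then $A_2\cup A_3$ lies in a half-tree at distance $n$ from $A_1$. By tameness, this half-tree and $A_1$ have disjoint images in the plane $\til S'$. So no two ends of $A_1$ link two ends of $A_2\cup A_3$. By symmetry, the ends of $A_1,A_2,A_3$ lie in three disjoint closed arcs, and one of these arcs misses $\partial\lambda$. Therefore every vertex is within $n$ of the root of a left or a right half-tree.

As $T$ is connected, some left half-tree and some right half-tree have roots at most $2n+1$ apart. They have no common end, so they are disjoint. The segment between their roots gives a certificate.
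\end{proof}

\subsection{Independent sheets}\label{sec-ind}

For each $m$ we fix reduced words $y_1,y_2\in F$ with two properties.
\begin{enumerate}
\item The word $y_k$ begins and ends with the $k$-th basis letter. Thus reduced words in $y_1,y_2$ are reduced in $F$.
\item Suppose that $F$ acts transitively on a set of size $m$ containing $t$ and $t'$, and that $u$ is reduced with $1\leq|u|\leq2n+1$. Then each of $y_1^{\pm1},y_2^{\pm1}$ has a prefix $wu$ with $t\cdot w=t'$.
\end{enumerate}
Such words exist. There are finitely many requirements, and they can be met one after another, because any two oriented edges of a finite connected graph with all valences at least three are joined by a reduced path. If (2) holds for a word, then it holds for its inverse. Put $F_m=\langle y_1,y_2\rangle$ and $\ell_m=\max(|y_1|,|y_2|)$.

\begin{prop}[Independence moves curves]\label{prop-step}
Let $S'\to Z\to\Sigma$ be saturated covers of level $i-1$, let $m$ be the degree of $Z$, and let $\LL$ be a finite set of $n$-tame pairs at $(b_1,\dots,b_i)$. Then there is a $Z$-step $S''$ from $S'$ with the following property. Suppose that $H<B_i$ virtually fixes a curve on $S''$ whose image in $\pi_1(Z)$ is nontrivial. Then for every conjugate $H'$ of $H$ and every $(\alpha_1,\alpha_2)\in\LL$, we have $\alpha_e(F_m)\cap H'=1$ for at least one $e$.
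\end{prop}

\begin{proof}
Let $B'<B_i$ be the finite index subgroup of braids that lift to $S'$ and $Z$. It contains $\Pi_i$. After adding to $\LL$ its images under a set of coset representatives, we need only treat conjugates of $H$ by elements of $B'$. Fix a hyperbolic metric on $Z$.

\medskip
\noindent\emph{Step 1: Many certificates.}
We claim that for each $C$ there is $\Delta_C$ with the following property. Let $(\alpha_1,\alpha_2)\in\LL$, and let $\lambda\subset\til S'$ be a geodesic line with unbounded image in $\til Z$. Then for some $e$ there are $\alpha_e$-certificates $(x_a,u_a)$ for $\lambda$, $1\leq a\leq C$, such that
\begin{enumerate}
\item[(i)] the images of the $x_a$ in $\til Z$ lie in distinct orbits of $F$, acting through $\alpha_e$;
\item[(ii)] the images of the $x_a$ in $\til Z$, and in $\Hyp$, are within $\Delta_C$ of one another.
\end{enumerate}

By Lemma \ref{lem-cross}, each $p\in\lambda$ has an $\alpha_1$-certificate at a point $x$ and an $\alpha_2$-certificate at a point $z$, both uniformly close to $p$. Associate to $p$ the $\alpha_1$-orbit of $x$ and the $\alpha_2$-orbit of $z$ in $\til Z$. Suppose that $p'$, with points $x',z'$, has the same two orbits. Project to $\Hyp$ and identify the points over $b_i$ with $\pi_1(\Sigma,b_i)$. Then
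$$x'=x\alpha_1(w),\qquad z'\in z\alpha_2(F),\qquad z=xg,\qquad z'=x'g',$$
where $w\in F$, and $g,g'$ lie in a fixed finite set. So $\alpha_1(w)g'\in g\alpha_2(F)$. By independence, $g$ and $g'$ determine $w$. Hence $|w|$ is bounded, and the images of $p,p'$ in $\til Z$ are within a uniform distance $\Delta'$.

Now choose $C^2$ points on $\lambda$ whose images in $\til Z$ are pairwise more than $\Delta'$ apart and lie in a ball of radius $C^2(\Delta'+1)$. They give $C^2$ different pairs of orbits, so at least $C$ orbits occur for one value of $e$. This proves the claim.

A \emph{pattern} will mean a member $\alpha_e$ of a pair in $\LL$, together with $C$ points $x_a\in\til S'$ over $b_i$ satisfying (i) and (ii), and $C$ reduced words $u_a$ with $1\leq|u_a|\leq2n+1$.

\medskip
\noindent\emph{Step 2: The cover $U$.}
Choose $A_0$ so that, for all maps in $\LL$, words of length at most $\ell_mr$ move points of $\Hyp$ by at most $A_0r$. By Lemma \ref{lem-cong}, there are regular covers $\Sigma_r\to\Sigma$ with systole greater than $(A_0+1)r$ and with $2$-power degree $D_r\leq e^{Ar}$. The constant $A$ does not depend on $C$. Let $d$ be the degree of $S'\to Z$, and fix $C$ with
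\begin{equation}\label{eq-C}
4e^{2A}(1-1/d)^C<1.
\end{equation}

If $x_a,x_{a'}$ belong to a pattern and $x_a\cdot w$ and $x_{a'}$ have the same image in $\Hyp$, then $|w|$ is bounded, by (ii). So their images in $\til Z$ are within a uniform distance $\Delta''$. Let $U_0\to Z$ be a nontrivial characteristic cover of $2$-power degree with systole greater than $\Delta''$. An iterated mod $2$ homology cover will do.

For $r\geq\Delta_C$, let $U\to Z$ correspond to the intersection of $\pi_1(U_0)$ with the preimage of $\pi_1(\Sigma_r)$. Then every pattern satisfies:
\begin{quote}
$(*)$ If $|w|\leq\ell_mr$, and $x_a\cdot w$ and $x_{a'}$ have the same image in $U$, then $a=a'$ and $w=1$.
\end{quote}
Indeed, the two points agree in $\Hyp$ by the choice of $\Sigma_r$, and then in $\til Z$ by the choice of $U_0$. So $a=a'$ by (i), and $w=1$ because $\kappa_e$ is injective.

\medskip
\noindent\emph{Step 3: The transversal.}
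Let $V$ and $V_0$ be the covers of $S'$ induced by $U$ and $U_0$. The fibre of $V$ over $b_i$ embeds in the product of the fibres of $V_0$ and $\Sigma_r$. In this step, implied constants do not depend on $r$.

By (ii), patterns have only $O(D_r)$ different images in $V$. The group $B'$ lifts to all of these covers. It permutes the fibre of $\Sigma_r$ commuting with the deck group, so it induces only $O(D_r)$ permutations of the fibre of $V$.

Fix $t\in Z$ over $b_i$, and choose a transversal $P$ over $t$ uniformly at random. For $g\in B'$, the set $gP$ is a uniformly random transversal over $gt$. Fix $g$, a pattern, and a reduced word $\gamma$ with $r$ letters from $y_1^{\pm1},y_2^{\pm1}$. Since $Z$ is saturated, $F$ acts transitively on its fibre over $b_i$. So for each $a$ and each of the $r$ letters, $\gamma$ has a prefix $wu_a$, with $u_a$ inside that letter, such that $(gt)\cdot w$ is the image of $x_a$ in $Z$.

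The resulting $Cr$ points $x_a\cdot w^{-1}$ lie over $gt$. By $(*)$ they have distinct images in $U$. As $V\to U$ has degree at most $d$, the probability that none of them lies over $gP$ is at most $(1-1/d)^{Cr}$. The probability that this happens for some $g$, some pattern and some $\gamma$ is therefore
$$O\bigl(D_r^2\,4^r(1-1/d)^{Cr}\bigr),$$
which tends to zero by \eqref{eq-C}. Fix $r$ and $P$ for which it never happens, and let $S''$ be a corresponding step.

\medskip
\noindent\emph{Step 4: Conclusion.}
Let $H'=gHg^{-1}$ with $g\in B'$. Then $H'$ virtually fixes a conjugacy class $c$ in $\pi_1(V,gP)$ whose image in $\pi_1(Z)$ is nontrivial. Let $\lambda\subset\til S'=\til V$ be the axis of a representative of its image in $\pi_1(V)$. Given a pair in $\LL$, take $e$ and a pattern of certificates for $\lambda$ from Step 1.

Suppose that $\alpha_e(\gamma)\in H'$ for some $1\neq\gamma\in F_m$. Conjugating by $\alpha_e(F_m)$ changes $g$ within $B'$, but does not change the class of $c$ in $\pi_1(V)$. So we may assume that $\gamma$ is cyclically reduced in $y_1,y_2$. Apply Step 3 to the first $r$ letters of $\gamma\gamma\gamma\cdots$. We get a point $x$ in the preimage $\til P$ of $gP$ such that $x\cdot\gamma^k$ converges to points on opposite sides of $\lambda$ as $k\to\pm\infty$.

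Represent $c$ by a loop in $V-gP$, and consider its finitely many lifts to lines with the same ends as $\lambda$. Each such line defines a subset of $\til P$: the points from which a ray to the left component of $\partial\til V-\partial\lambda$ has even intersection number with the line. This finite collection of subsets depends only on the class $c$, since inserting the square of a meridian changes no parity.

A power of $\alpha_e(\gamma)$ preserves $gP$ and $c$. Lifting the pushing isotopy gives a lift of this power to $\til V$ that fixes the circle at infinity. It permutes our subsets, so a further power preserves each of them. Hence, for some $q\geq1$, the points $x\cdot\gamma^{qk}$, $k\in\Z$, lie all inside or all outside one such subset. This is impossible, because they accumulate on both sides of $\lambda$.
\end{proof}

\begin{defn}\label{def-stage}
Let $Z=S_{i_0}$ be a saturated cover of level $i_0$ and degree $m$. Put $i_1=i_0+\ell_m^2$. A \emph{stage} over $Z$ is a sequence of $Z$-steps
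$$S_{i_1}\to\cdots\to S_{i_0+1}\to S_{i_0},$$
where $S_i$ is given by Proposition \ref{prop-step} for a finite set $\LL_i$ of $n$-tame pairs.
\end{defn}

All of these covers are saturated, by Lemma \ref{lem-sat}. The reason for branching only over transversals is that a fixed curve at the top of a stage then produces one at the bottom.

\begin{prop}[Fixed curves descend]\label{prop-stage}
Suppose that $H<B_{i_1}$ virtually fixes a curve on $S_{i_1}$, and let $H_i$ be its image in $B_i$. Then $H_{i_0}$ virtually fixes a curve on $Z$. Moreover, one of the following holds.
\begin{enumerate}
\item For some $i\in(i_0,i_1]$, every conjugate $H'$ of $H_i$ and every pair in $\LL_i$, the group $\alpha_1(F)\cap H'$ is cyclic.
\item For every $i\in(i_0,i_1]$, every conjugate $H'$ of $H_i$ and every pair in $\LL_i$, we have $\alpha_e(F_m)\cap H'=1$ for some $e$.
\end{enumerate}
\end{prop}

\begin{proof}
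Let $t_i\in Z$ be the point used in the $i$-th step. Suppose first that, for some $i$, the group $H$ virtually fixes a nontrivial \emph{element} $z\in\pi_1(Z,t_i)$. Then it virtually fixes a curve on $Z$. Let $(\alpha_1,\alpha_2)$ be any tame pair. A finite index subgroup of $\alpha_1(F)\cap H_i$ consists of pushes that fix $z$, along loops that lift to loops at $t_i$. Such a push acts on $\pi_1(Z,t_i)$ as conjugation by the lifted loop. So the lifted loops lie in the centralizer of $z$, which is cyclic. Since the free group $\alpha_1(F)$ injects into $\pi_1(\Sigma)$, it follows that $\alpha_1(F)\cap H_i$ is cyclic. Conjugates of tame pairs are tame, so (1) holds.

Suppose now that there is no such $i$. We show by induction on $i$ that every curve on $S_i$ virtually fixed by $H$ has nontrivial image in $\pi_1(Z)$. Applied to the given curve, this proves the first assertion. Its images in the surfaces $S_i$ then give (2), by Proposition \ref{prop-step}.

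The case $i=i_0$ is clear. Let $U,V,P$ be the data of the $i$-th step. A virtually fixed curve on $S_i$ gives a virtually fixed conjugacy class $c$ of infinite order in $\pi_1(V,P)$. If its image in $\pi_1(V)<\pi_1(S_{i-1})$ is nontrivial, we are done by induction.

Otherwise $c$ lifts to a loop $\til c$ in $\til V-\til P$, contained in some disc. Consider the subsets $I\subset\til P$ such that $\til c$ still has infinite order when all cone points outside $I$ are erased. This property depends only on the part of $I$ in the disc. So minimal such subsets exist, and they all lie in the disc. Each has at least two points. Their union is a finite set that depends only on the conjugacy class of $\til c$ in $\pi_1(\til V,\til P)$.

Every element fixing $c$ has a lift to $\til V$ that preserves this class. Hence there are distinct $p,p'\in\til P$ such that each element of a finite index subgroup of $H$ has a lift fixing both. An arc from $p$ to $p'$ projects to a virtually fixed element of $\pi_1(Z,t_i)$, which is trivial by assumption. So $p$ and $p'$ have the same image in $U$. Since $P$ is a transversal, they have the same image in $V$. The arc therefore projects to a virtually fixed curve on $V$, and so on $S_{i-1}$, with trivial image in $\pi_1(Z)$. This contradicts the inductive hypothesis.
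\end{proof}

\subsection{Stretching in the curve graph}\label{sec-stretch}

This subsection does not depend on the previous two. Fix a closed surface $S$, a word metric on $\Mod(S)$, and constants $\epsilon>0$ and $\Lambda\geq1$. Let $x_0,\dots,x_R$ be a path in $\Mod(S)$ with steps of length at most one. An interval $[s,t]$ of times is \emph{thin} if $t-s\geq\Lambda$ and some simple curve $c$ satisfies
$$\|x_s^{-1}c\|\leq\epsilon(t-s)\quad\text{and}\quad\|x_t^{-1}c\|\leq\epsilon(t-s).$$
In particular, $[s,t]$ is thin if $t-s\geq\Lambda$ and $d(x_s,x_t)\leq\epsilon(t-s)$. An integer time is \emph{free} if it lies in no thin interval.

The next argument is related to the treatment of product regions by Behrstock and Minsky \cite{BM}, and to the counting of subsurfaces in \cite{BBKL}. Its useful feature is that the proportion $1/2$ does not depend on $S$.

\begin{prop}[Free times give stretching]\label{prop-stretch}
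If $R$ is sufficiently large and at least $R/2$ times are free, then $d_S(x_0,x_R)\geq\log^4R$.
\end{prop}

\begin{proof}
Implied constants depend only on $S$, the metric, $\epsilon$ and $\Lambda$. Let $\beta>0$ be small in terms of $\epsilon$ and the constants of Theorem \ref{thm-mm}. Given a free time $\tau$, call an interval \emph{remote} if its distance from $\tau$ is at least $\Lambda$ and at least $1/\beta$ times its length. Any interval with endpoint $\tau$ can be cut into $O(\log R)$ \emph{pieces}, each of which is remote or has length one.

\medskip
\noindent\emph{Step 1: If $\tau$ is free and $Y\neq S$, then $d_Y(x_\tau,x_s)=O(\log R)$ either for all $s\leq\tau$ or for all $s\geq\tau$.}

Otherwise, on each side of $\tau$ there is a remote piece whose endpoints have $d_Y>K$. Let $c$ be a boundary curve of $Y$. Theorem \ref{thm-mm}(3) gives $s\leq\tau-\Lambda$ and $t\geq\tau+\Lambda$ with $\|x_s^{-1}c\|\leq K\beta(\tau-s)$ and $\|x_t^{-1}c\|\leq K\beta(t-\tau)$. Then $[s,t]$ is thin and contains $\tau$, a contradiction.

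\medskip
\noindent\emph{Step 2: If $s\leq\tau\leq t$ and $\tau$ is free, then}
$$d_S(x_s,x_t)\geq d_S(x_s,x_\tau)+d_S(x_\tau,x_t)-O(\log^3R).$$

We work in $\CC(S)$, and consider the initial segment along which the geodesics from $x_\tau$ to $x_s$ and to $x_t$ fellow travel. Each point of this segment is within $O(\log R)$ of a geodesic joining the endpoints of a piece of $[s,\tau]$, and likewise for a piece of $[\tau,t]$. There are $O(\log^2R)$ pairs of pieces.

Suppose the segment is longer than a large multiple of $\log^3R$. Then two of its points, a large multiple of $\log R$ apart, have the same pair. Both pieces are then remote. By hyperbolicity, their endpoints can be named $x,x'$ and $z,z'$ so that the geodesics $[x,z]$ and $[x',z']$ are more than $2$ apart, and
$$d_Y(x,z)\leq2d_Y(x,x')+2d_Y(z,z')+K$$
holds for $Y=S$. This inequality holds for $Y\neq S$ too. Indeed, two curves not cutting $Y$ are at distance at most $2$, so Theorem \ref{thm-mm}(2) bounds one of $d_Y(x,z)$ and $d_Y(x',z')$ by $K$.

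The distance formula, with thresholds $5K$ and $K$, now gives
$$d(x,z)\leq K'\bigl(d(x,x')+d(z,z')+1\bigr),$$
where $K'$ does not depend on $\beta$. The right side is at most $2K'\beta$ times the time between $x$ and $z$. So $\tau$ lies in a thin interval, a contradiction.

\medskip
\noindent\emph{Step 3: Counting domains.}
Put $D=\log^4R$, and let $\xi$ bound the length of a chain of nested domains. Induction on the length of a chain gives the following principle. Suppose a finite family of domains, possibly with repetitions, has the property that for every $Y$, all but at most one of its members in $Y$ lie in one of $O(D)$ proper subdomains of $Y$. Then the family has $O(D^\xi)$ members. Note that a subdomain of $Y$ not cut by a vertex $v$ of $\CC(Y)$ lies in one of at most three proper subdomains determined by $v$.

First suppose that $d_Y(x,y)\leq2D$ for all $Y$. By Theorem \ref{thm-mm}(2), the principle applies to the domains with $d_Y(x,y)>K$. So $d(x,y)=O(D^{\xi+1})$.

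Choose free times $\tau_0<\cdots<\tau_q$ with gaps at least $\sqrt R$ and with $q\geq\sqrt R/4$. The interval $[\tau_{i-1},\tau_i]$ is not thin, so its endpoints are more than $\epsilon\sqrt R$ apart in $\Mod(S)$. By the previous paragraph, there is a domain $Y_i$ with
$$d_{Y_i}(x_{\tau_{i-1}},x_{\tau_i})>2D.$$
Assume that $d_S(x_0,x_R)<D$. Then no $Y_i$ equals $S$, by Step 2.

By Step 1, every $Y\neq S$ has an index $i(Y)$ with the following property. In $\CC(Y)$, the point $x_{\tau_i}$ is within $O(\log R)$ of $x_0$ for $i<i(Y)$, and within $O(\log R)$ of $x_R$ for $i\geq i(Y)$. It follows that $i(Y_i)=i$ and $d_{Y_i}(x_0,x_R)>D$.

For each $Y$ fix a geodesic in $\CC(Y)$ from $x_0$ to $x_R$. If $Y_i\subsetneq Y$, some vertex $v_i$ of this geodesic does not cut $Y_i$. When $Y=S$ there are $O(D)$ possibilities for $v_i$. When $Y\neq S$ and $i\neq i(Y)$, apply Theorem \ref{thm-mm}(2) to $x_{\tau_{i-1}}$ and $x_{\tau_i}$. It shows that $v_i$ is within $O(\log R)$ of an end of the geodesic, which again leaves $O(D)$ possibilities. The principle gives $q=O(D^\xi)$, which is false for large $R$.
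\end{proof}

We also need a variant of Gromov's local-to-global principle \cite[7.2]{Gromov}.

\begin{lemma}[Local to global]\label{lem-ltg}
Given $\delta$ and $K$, the following holds for all large integers $R$. Let $p_0,\dots,p_k$ be vertices of a $\delta$-hyperbolic graph with $d(p_t,p_{t+1})\leq K$. Suppose that $d(p_s,p_t)\geq\log^2R$ whenever $R\leq t-s\leq7R$. Then $d(p_0,p_k)\geq k/(3R)-C$, where $C$ depends only on $K$ and $R$.
\end{lemma}

\begin{proof}
There is $h=O(\log R)$ such that, for $0\leq t-s\leq7R$, a geodesic $[p_s,p_t]$ lies within $h$ of $\{p_u:s\leq u\leq t\}$ \cite[III.H.1.6]{BH}. Let $s=3jR$ and $t=s+3R$. Assign to each vertex of $[p_s,p_t]$ such a time $u$, giving the endpoints the times $s$ and $t$. Adjacent vertices get times less than $R$ apart. So some vertex $v$ gets a time $u_j\in[s+R,t-R]$.

Consider the quadrilateral with vertices $p_{u_{j-1}},p_s,p_t,p_{u_{j+1}}$. The sides $[p_{u_{j-1}},p_s]$ and $[p_t,p_{u_{j+1}}]$ lie within $h$ of points $p_u$ with $R\leq|u-u_j|\leq4R$. So they are far from $v$, and $v$ is within $2\delta$ of $[p_{u_{j-1}},p_{u_{j+1}}]$.

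Thus consecutive points of the sequence $(p_{u_j})$ are at least $\log^2R$ apart, while the Gromov product of the two neighbours of each point is $O(\log R)$. The usual induction gives $d(p_{u_0},p_{u_j})\geq j$.
\end{proof}

\section{Hyperbolic regluings}\label{sec-main}

We keep $G$ and $X$ as in Section \ref{sec-prel}, and take $G_0$ and $\PP$ from Lemma \ref{lem-types}.

\begin{theorem}\label{thm-main}
The action of $G$ on $X$ admits a hyperbolic regluing.
\end{theorem}

Since $G$ is torsion-free, the monodromy is then injective, and Theorem \ref{thm-main-intro} follows. We first construct the moves, then the cover $S$, and finally assign moves to hyperplanes.

\medskip
\noindent\textbf{Constructing tracks:}
For each type $\pp$, let $\Gamma_\pp\subset\Sigma-\{*\}$ be the $1$-skeleton of a triangulation of $\Sigma$, with these graphs in general position. Subdivide them finely, so that each edge contains at most one intersection point. By Lemma \ref{lem-types}(2), we can colour the edges of each $\Gamma_\pp$ with the two colours of $\pp$ so that edges of different graphs meet only if their colours are distinct and do not cross. We also arrange that both colours occur on every edge of the original triangulation. Then the monochromatic components of $\Gamma_\pp$ are trees.

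Thicken these trees slightly to closed \emph{discs}. Two different discs are disjoint if their colours are equal or cross. A vertex of $\Gamma_\pp$ lies only in the discs of the trees that contain it.

A particle of type $\pp$ is given a \emph{rest point} near each vertex of $\Gamma_\pp$, in the same discs as that vertex. In each disc of $\Gamma_\pp$ it is given an embedded tree that joins its rest points there. We require the trees of different particles in one disc to be disjoint. Disjoint trees do not separate a disc, so we can always add another particle. A resting configuration is one in which every particle is at one of its rest points.

A \emph{label} of colour $j$ for a particle of type $\pp$ is either the symbol $\emptyset$ or an edge of $\Gamma_\pp$ of colour $j$. If the label is an edge and the particle rests at one of its ends, the particle travels through its tree to the other end. Otherwise it stays fixed. A label of colour $j$ for every particle defines a move, supported in the discs of colour $j$. Moves of crossing colours have disjoint supports.

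\medskip
\noindent\textbf{Fixing constants:}
At each vertex of each $\Gamma_\pp$, choose edge loops that represent the images of the basis of $F$ under $\kappa_1$ and $\kappa_2$, using one path to the base point. Let $M$ bound their lengths, and take $L$ from Lemma \ref{lem-types}(3). A \emph{block} is a geodesic of length $L$ in $X$. We assign to each block a type $\{j,k\}$ such that $(jk)^M$ occurs in its sequence of colours.

Consider the $i$-th particle and a block of its type. Fix a resting configuration of the first $i$ particles at the start of the block, and labels for the first $i-1$ particles along it. Every choice $\omega$ of labels for the $i$-th particle along the block now gives a path $\gamma_\omega$ in $\Conf_i$. We write $\omega=\emptyset$ if all these labels are $\emptyset$.

\begin{lemma}[Blocks give tame pairs]\label{lem-block}
There is $n$, independent of the particles, with the following property. For $e=1,2$ and each basis element $f$ of $F$, there is a choice $\omega(e,f)$ such that $\gamma_{\omega(e,f)}\gamma_\emptyset^{-1}$ is homotopic to a loop $\alpha_e(f)$ in which only the $i$-th particle moves. The pair $(\alpha_1,\alpha_2)$ is $n$-tame at the starting configuration.
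\end{lemma}

\begin{proof}
Let the particle start at $v$. As the block contains $(jk)^M$, some choice of labels makes it follow the chosen edge loop for $\kappa_e(f)$. Call its trajectory $p(t)$. Extend the motion of the first $i-1$ particles to an isotopy $\phi_t$ of $\Sigma$ that is supported, along each edge of the block, in the discs of the colour of that edge. Let $\alpha_e(f)$ be the path $\phi_t^{-1}(p(t))$ followed by the reverse of $\phi_t^{-1}(v)$. It represents the required loop in $\Conf_i$, and it is homotopic to $p$ in $\Sigma$.

Let $D$ bound the diameters of lifts of the discs to $\Hyp$. A lift of $\alpha_e(f)$ stays within $2LD$ of its starting point. So a lift $T\to\Hyp$ of $\alpha_e$ is at uniformly bounded distance from one of finitely many quasi-isometric embeddings. This gives $n$.
\end{proof}

\noindent\textbf{Constructing the cover:}
Join each resting configuration of the first $i$ particles to $(b_1,\dots,b_i)$ by a fixed isotopy. Use these isotopies to transport the pairs of Lemma \ref{lem-block}. There are finitely many colour sequences, labels and configurations, so we obtain a finite set $\LL_i$ of $n$-tame pairs. It depends only on the first $i$ particles.

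Let $\sigma$ be a positive integer. Starting from $\Sigma$, which is saturated, build $\sigma|\PP|$ stages one on top of another, using the sets $\LL_i$. All particles of one stage are given the same type, and there are $\sigma$ stages of each type. Let $N$ be the total number of particles, and put $S=S_N$.

\begin{prop}[Exponential decay]\label{prop-decay}
There is $\theta>0$, independent of $\sigma$, with the following property. Suppose that $H<B_N$ virtually fixes a curve on $S$, and let $E\to\Conf_N$ be the corresponding covering space. Let $z,z'\in E$ lie over resting configurations. Choose all labels along a geodesic of length $t$ in $X$ independently and uniformly. Then the resulting path from $z$ ends at $z'$ with probability at most $\exp(-\theta\sigma\lfloor t/L\rfloor)$.
\end{prop}

\begin{proof}
Cut the geodesic into $\lfloor t/L\rfloor$ blocks and a remainder. Let $E_i\to\Conf_i$ correspond to the image $H_i$ of $H$. Our event implies, for each $i$, that the projected path in $E_i$ ends at the image of $z'$. This $i$-th event depends only on the labels of the first $i$ particles. We bound its probability conditional on the labels of the first $i-1$ particles, and multiply the bounds.

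At each vertex of the geodesic, the positions of the first $i-1$ particles are now known. Consider the space of square-summable functions on the points of $E_i$ over resting configurations with those positions. Each choice $\omega$ of labels for the $i$-th particle along a block gives a unitary operator $\mathcal U_\omega$ between the spaces at the two ends of the block. Let $\mathcal A$ be the average of these operators. The conditional probability is a matrix coefficient of a product of such averages, so it is at most the product of the norms $\|\mathcal A\|\leq1$.

\medskip
\noindent\emph{Claim.} Let $y,y'\in F$ have length at most $\ell$ and freely generate a subgroup $F'$. Suppose that for every conjugate $H'$ of $H_i$ and every pair in $\LL_i$, the group $\alpha_e(F')\cap H'$ is cyclic for some $e$. Then $\|\mathcal A\|\leq\exp(-\theta/\ell^2)$ for every block of the same type as the $i$-th particle.

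\medskip
We use Kesten's theorem \cite{Kesten} that the simple random walk operator of a free group of rank two has norm $\sqrt3/2$. An action with cyclic stabilizers gives a representation weakly contained in the regular one. So for such an action, each square-summable function is moved by at least half its norm by one of the two generators.

Let $\nu$ bound the number of vertices of each $\Gamma_\pp$, and let $\zeta$ be a unit vector. The restriction of $\zeta$ to the fibre over some configuration has squared norm at least $1/\nu$. By Lemma \ref{lem-block}, the operator $\mathcal U_\emptyset^{-1}\mathcal U_{\omega(e,f)}$ preserves this fibre and acts on it as $\alpha_e(f)$. The points of the fibre with cyclic stabilizer in $\alpha_e(F')$ form an $\alpha_e(F')$-invariant set. By hypothesis these two sets cover the fibre, so one of them carries squared norm at least $1/(2\nu)$. Apply Kesten's theorem there, and write $y$ or $y'$ as a product of at most $\ell$ letters. We find $\omega=\omega(e,f)$ with
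$$\|\mathcal U_\omega\zeta-\mathcal U_\emptyset\zeta\|^2\geq\frac1{8\nu\ell^2}.$$
Every choice of labels for one particle along a block has probability at least some $p>0$, depending only on $L$ and the graphs $\Gamma_\pp$. By the parallelogram law,
$$\|\mathcal A\zeta\|\leq1-2p+p\,\|\mathcal U_\omega\zeta+\mathcal U_\emptyset\zeta\|\leq1-\frac p{32\nu\ell^2}.$$
This proves the claim with $\theta=p/(32\nu)$.

\medskip
By downward induction, Proposition \ref{prop-stage} applies to every stage. In its case (1), the claim applies to one particle of the stage with $\ell=1$. In case (2), it applies to all $\ell_m^2$ particles with $\ell=\ell_m$. Either way, the stage contributes a factor $e^{-\theta}$ for each block of its type. There are $\sigma$ stages of each type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Put $Q_R=G_0\cap W(28R)$, with the notation of Lemma \ref{lem-cong}. Two different hyperplanes crossed by a geodesic of length at most $7R$ lie in different $Q_R$-orbits. Otherwise the product of their reflections would lie in $W(28R)$, although it is conjugate to a nontrivial element of length at most $28R$. Also, the number of $Q_R$-orbits of geodesics of length at most $7R$ is at most $e^{AR}$, where $A$ depends only on $G_0$, $W$ and $X$.

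Choose $\sigma$ so large that
$$\eta:=\frac{\theta\sigma}{2L}\geq8(A+6).$$
This fixes $N$ and $S$. Join each state to the base state by a path in $\Conf^\circ$. A move performed from a state then defines an element of $\Mod(S)$. Choose a finite generating set containing all these elements. A geodesic of length $R'$ in $X$, with labels and an initial state, thus gives a path $x_0,\dots,x_{R'}$ in $\Mod(S)$ with steps of length at most one.

Suppose that its labels are independent and uniform. Fix $s<t$, and condition on the labels before time $s$. If $[s,t]$ is thin, then $x_s^{-1}x_t$ takes $c'$ to $c$ for some simple curves with $\|c\|,\|c'\|\leq\epsilon(t-s)$. For given $c,c'$ and a given state at time $t$, this confines the braid to one coset of the stabilizer of $c$ in $\pi_1(\Conf^\circ)$. By Proposition \ref{prop-decay}, the conditional probability that $[s,t]$ is thin is at most
$$K_1e^{K_1\epsilon(t-s)}e^{-2\eta(t-s)},$$
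where $K_1$ does not depend on $\epsilon$, $s$ or $t$. Choose $\epsilon$ small and then $\Lambda$ large, so that this is at most $e^{-\eta(t-s)}$ whenever $t-s\geq\Lambda$.

Let $R\leq R'\leq7R$, and suppose that fewer than $R'/2$ times are free. A minimal family of thin intervals covering the remaining times splits into two families of disjoint intervals. One of them covers at least $R'/4$ integers, so it has total length at least $R'/8$. There are at most $2^{R'+1}$ families of disjoint intervals of positive length. Hence the probability that fewer than $R'/2$ times are free is at most
\begin{equation}\label{eq-bad}
2^{7R+1}e^{-\eta R/8}\leq2e^{-(A+1)R}.
\end{equation}

Now choose labels of the appropriate colour, independently and uniformly, for each particle and each $Q_R$-orbit of hyperplanes. This defines a regluing. The labels along any geodesic of length at most $7R$ are independent. Sum \eqref{eq-bad} over the $Q_R$-orbits of geodesics with length in $[R,7R]$, and over the initial states. The number of states does not depend on $R$, so the sum tends to zero.

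For large $R$ there is therefore a regluing in which every geodesic of length $R'\in[R,7R]$ has at least $R'/2$ free times. By Proposition \ref{prop-stretch}, each of them has $d_S(x_0,x_{R'})\geq\log^4R$. By Lemma \ref{lem-ltg}, all geodesics of $X$ make uniform linear progress in $\CC(S)$. Since $Q$ acts properly and cocompactly on $X$, its orbit map to $\CC(S)$ is a quasi-isometric embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro}]
Closed hyperbolic $3$-manifold groups are cubulated \cite{KM,BW}. So are the groups of closed arithmetic hyperbolic manifolds of simplest type \cite{BHW}, which exist in all dimensions. Theorem \ref{thm-main-intro} gives a convex cocompact embedding in $\Mod(S)$ of the fundamental group of a finite cover. It is the monodromy of an $S$-bundle \cite{EE}, whose fundamental group is hyperbolic by \cite{Ham,MS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro}]
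Apply Theorem \ref{thm-intro} to a closed hyperbolic $3$-manifold that fibers over the circle. The finite cover also fibers. Let $Q$ be its fundamental group, and restrict the $S$-bundle to a fibre, with fundamental group $Q'$. The fundamental group of the resulting $4$-manifold embeds in that of the whole bundle, which is hyperbolic. If it were itself hyperbolic, then $Q'$ would embed quasi-isometrically in $\CC(S)$ \cite{FM,KL08}, and so would be undistorted in $Q$. This is impossible for an infinite normal subgroup of infinite index in a hyperbolic group.
\end{proof}

We close by noting that the surface group $Q'$ in the last proof is purely pseudo-Anosov but not convex cocompact. The construction gives no useful bound on the genus of $S$ or on the index of $Q$ in $G$, and we do not know whether passing to a finite index subgroup is necessary.

\end{document}
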